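\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\renewcommand\labelenumi{(\roman{enumi})}
\def\A{\mathbb A}\def\F{\mathbb F}\def\P{\mathbb P}\def\Q{\mathbb Q}
\def\Z{\mathbb Z}\def\G{\mathbb G}\def\O{\mathcal O}\def\L{\mathcal L}
\def\D{\mathcal D}\def\m{\mathfrak m}\def\n{\mathfrak n}
\def\pD{{}^p\!D}
\begin{document}
\title{Manin's conjecture for cubic threefolds over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
For every smooth cubic threefold over a finite field of sufficiently large characteristic, we prove the asymptotic formula of Manin and Peyre, with a power saving, for its points over the rational function field that lie on no line. Equivalently, Birch's asymptotic formula holds for these cubic forms in five variables, with one additional term coming from the lines. This is below the square-root barrier of the circle method.

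We compare the cohomology of the space of solutions with that of a space of arcs. Multiple covers of lines obstruct the comparison, and we remove them by making the curves pass through many general points. A M\"obius inversion then produces the singular series. It converges because of the monodromy of the six lines through a point.
\end{abstract}
\tableofcontents

\section{Introduction}
The circle method counts the zeros of a nonsingular form of degree $d$ in $n$ variables when $n$ is large. Birch \cite{Birch} required $n>(d-1)2^d$ over $\Q$, as did Lee \cite{Lee} over $\F_q(t)$. Hase-Liu \cite{HL} recently lowered the latter condition to $n>2d(d-1)$ for large $q$, leaving the optimal range open. For cubic forms, Browning and Vishe \cite{BV} reach $n\ge8$. For diagonal forms, the work of Sawin \cite{Sawin} and Hase-Liu \cite{HL2} reaches the square-root barrier $n>2d$. Manin's conjecture predicts an asymptotic formula for all $n>d$, once accumulating subvarieties are removed.

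We treat cubic forms in five variables. For cubics this is the last case in which Birch's formula makes sense, since in four variables the product of local densities no longer converges absolutely. The components of the spaces of rational curves on cubics were determined by Coskun and Starr \cite{CS}; see \cite{Kitagawa} for positive characteristic. Counting over a fixed finite field requires control of their cohomology in a range that grows linearly with the degree. Results of this kind were obtained by Browning and Sawin \cite{BS} for affine hypersurfaces in exponentially many variables, and by Das, Lehmann, Tanimoto and Tosteson \cite{DLTT} for split quartic del Pezzo surfaces.

Let $F\in\F_q[x_1,\ldots,x_5]$ be a cubic form defining a smooth threefold $X\subset\P^4$, and let $S$ be the Fano surface of lines on $X$. Put $P_e=H^0(\P^1,\O(e))$ and
\[N_e(F)=\#\{g\in P_e^5\colon F(g)=0\}.\]
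For a closed point $v$ of $\P^1$ with residue field $\F_v$ of order $q_v$, put
\[\tau_v=q_v^{-4}\#\{x\in\F_v^5\setminus0\colon F(x)=0\},\qquad \ell_v(F)=\frac{\tau_v}{1-q_v^{-2}}.\]
By Hensel's lemma, $\ell_v(F)$ is the usual $v$-adic density of zeros of $F$. Since $\tau_v=1+O(q_v^{-3/2})$, the products below converge absolutely and are positive.

\begin{thm}\label{thm:main}
There are absolute constants $p_0,e_0,\eta>0$ such that, if $\F_q$ has characteristic $p\ge p_0$ and $e\ge e_0$, then
\[N_e(F)=q^{2e+4}\Big(\prod_v\ell_v(F)+q^{-2}\#S(\F_q)+O(q^{-\eta e})\Big).\]
Moreover, the number of morphisms $\P^1\to X$ over $\F_q$ of degree $e$ whose image is not a line equals
\[\frac{q^{2e+4}}{q-1}\Big(\prod_v\tau_v+O(q^{-\eta e})\Big).\]
\end{thm}

The second formula is Manin's conjecture for $X$ over $\F_q(t)$, with Peyre's constant \cite{Peyre}. There are two restrictions compared with \cite{HL}: the coefficients of $F$ are constant, and the bound $p_0$ is not explicit.

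The proof starts from the fact that the solutions of $F(g)=0$ form a cone $Z_e$, as do the formal arcs satisfying this equation. An equivariant sheaf on the arc space therefore has the same cohomology as its pullback to $Z_e$. We pass from this to open subsets by induction on the order of vanishing of $g$, using Drinfeld's model of the arc space \cite{Drinfeld} (compare \cite{BNS}). There are three difficulties.

First, the comparison is valid only at sufficiently free curves. Section \ref{sec:free} shows that the other curves are covers of lines or have large codimension. This is in the spirit of Lehmann, Riedl and Tanimoto \cite{LRT}, with B\'ezout's theorem replacing generic smoothness. Second, covers of lines have codimension zero. Sections \ref{sec:local} and \ref{sec:coh} show that their effect disappears for curves through many general points. Third, base points occur in codimension one, so a dimension count does not make M\"obius inversion converge. Section \ref{sec:series} gains the missing cancellation by first integrating over the positions of the base points.

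The second term in Theorem \ref{thm:main} has a simple origin.

\begin{lem}\label{lem:lines}
The number of $g\in P_e^5$ over $\F_q$ that lie in the cone over a geometric line of $X$ is $q^{2e+2}\#S(\F_q)+O(q^{e+4})$.
\end{lem}
\begin{proof}
The coefficient vectors of $g$ span a subspace defined over $\F_q$. If it has dimension two, it is the cone over a rational line, and each such line accounts for $q^{2e+2}+O(q^{e+2})$ solutions. The remaining $g$ number $O(q^{e+4})$.
\end{proof}

\section{Preliminary lemmas}
Until Section \ref{sec:series}, the form $F$ is defined over an algebraically closed field $k$ whose characteristic $p$ exceeds an absolute constant. All constants are independent of $k$ and $F$.

Let $\hat X\subset\A^5$ be the cone over $X$, let $\hat X^*=\hat X\setminus0$, and write $\hat\ell$ for the plane over a line $\ell\subset X$. Let $Z_e\subset P_e^5$ be the scheme $F(g)=0$, and let $U_e$ be the union of its linear subspaces $\hat\ell\otimes P_e$. A non-zero $g$ factors as $wg'$, where $g'$ is \emph{primitive}, meaning that it vanishes nowhere on $\P^1$. The zeros of $w$ are the \emph{base points} of $g$.

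We use the following facts from \cite{CG}, which pass to large characteristic by spreading out. The threefold $X$ contains no plane or quadric surface. The Albanese map $S\to\mathrm{Alb}$ is an immersion, and $T_0\mathrm{Alb}$ can be identified with $k^5$ so that $T_\ell S=\hat\ell$. In particular, $S$ contains no rational curve. The lines through a general point of $X$ form six reduced points on a smooth conic. The union $\Sigma_\ell$ of the lines meeting $\ell$ is a surface.

Let $X^\circ$ be the open set over which the universal line is a finite \'etale cover $\pi$ of degree six, and put $\mathcal W=\pi_*\Q_2/\Q_2$. A \emph{$D$-section} is the divisor cut out on $X$ by a form of degree $D$ not divisible by $F$.

\begin{lem}\label{lem:mono}
There is an absolute constant $D_0$ such that each $\Sigma_\ell$ lies in a $D_0$-section and the following holds. If $g\colon\P^1\to X$ lies in no $D_0$-section, then it meets $X^\circ$ and the pullback of $\pi$ along $g$ is connected.
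\end{lem}
\begin{proof}
For $j\le3$, let $X_j\to X^\circ$ parametrize sets of $j$ lines through a point, and let $\phi_j\colon X_j\to\mathrm{Alb}$ be their sum. As a general point $x$ moves, the differential of the class of a line $\ell$ through $x$ has image $\hat\ell$. Any three of these planes are independent modulo $x$, since three points of a smooth conic are not collinear. Hence $\phi_j$ is non-constant on every component of $X_j$.

The images in $X$ of the fibers of the $\phi_j$, the set $X\setminus X^\circ$ and the $\Sigma_\ell$ thus form a bounded family of non-dense subsets. Each lies in a $D_0$-section for a suitable $D_0$. If the pullback of $\pi$ is disconnected, then $g$ lifts rationally to some $X_j$, and $\phi_j$ is constant on the lift.
\end{proof}

We take coefficients in $\F_2$ or $\Q_2$ and use three standard properties of constructible complexes on schemes of finite type \cite{BBD,Springer}.
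\begin{itemize}
\item[(P1)] $K\in\pD^{\ge a}$ if and only if $i_Y^!K\in D^{\ge a-\dim Y}$ for every closed subset $Y$. The class $\pD^{\ge a}$ is preserved by $i^!$ and $Ri_*$ for locally closed embeddings $i$.
\item[(P2)] If $Y'\subset Y\times\A^u$ is cut out by $u'$ equations, then pullback sends $\pD^{\ge a}(Y)$ into $\pD^{\ge a+u-u'}(Y')$.
\item[(P3)] Call $K$ on an affine cone $Y$ \emph{conical} if its pullbacks by the action and the projection $\G_m\times Y\to Y$ are isomorphic. Then $R\Gamma(Y,K)$ is the stalk of $K$ at the vertex.
\end{itemize}
We also need formal gluing, due to Fujiwara and Gabber, in the non-Noetherian form of \cite[Theorems 5.4 and 6.4]{BM}.
\begin{itemize}
\item[(P4)] Let $A\to B$ be a ring map and $I\subset A$ a finitely generated ideal with $A/I^j\cong B/I^jB$ for all $j$. Then \'etale cohomology with torsion coefficients and supports in $V(I)$ is unchanged by pullback to $B$.
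\end{itemize}

\begin{lem}\label{lem:conf}
Let $\mathcal V_1,\ldots,\mathcal V_j$ be lisse $\Q_2$-sheaves on a smooth connected curve $\Gamma$, at least $j'$ of which have no non-zero section. Then $\boxtimes\mathcal V_i$ has no cohomology in degrees below $j'/2$ on the space of $j$-tuples of distinct points.
\end{lem}
\begin{proof}
Use the Leray spectral sequence for the inclusion in $\Gamma^j$, as in \cite{Totaro}. The $u$th direct image is a sum of restrictions of $\boxtimes\mathcal V_i$ to diagonals of codimension $u$. On such a diagonal, at least $j'-2u$ of the distinguished coordinates are unconstrained. By the K\"unneth formula it contributes only in degrees at least $u+\max(j'-2u,0)\ge j'/2$.
\end{proof}

\section{Bounding the non-free locus}\label{sec:free}
For $0\ne g\in Z_e$, let $\mathcal E_g$ be the kernel of $\nabla F(g)\colon\O(e)^5\to\O(3e)$, and let $\lambda(g)$ be the least degree of a summand of this rank four bundle. If $g=wg'$ with $\deg w=\theta$, then $\mathcal E_g=\mathcal E_{g'}(\theta)$ and the entries of $\nabla F(g)$ have greatest common divisor $w^2$. Hence, for $u\le e$, the map $\nabla F(g)\colon P_{e-u}^5\to P_{3e-u}$ has corank $2\theta+h^1(\mathcal E_g(-u))$.

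\begin{defn}
Let $7\sigma\le e$. We call $g$ \emph{$\sigma$-free} if this corank is at most $2\sigma$ for $u=7\sigma$.
\end{defn}

This is an open condition depending only on $g'$ and $\theta$. It implies $\theta\le\sigma$ and $\lambda(g)\ge5\sigma-1$, and it holds if $\theta\le\sigma$ and $\lambda(g)\ge7\sigma$. This section proves the following bound.

\begin{prop}\label{prop:free}
There are absolute constants $\delta>0$ and $C\ge4$ such that $\dim Z_e\le2e+C$ for all $e$. Moreover, for $\sigma\le\delta e$, the points of $Z_e\setminus U_e$ that are not $\sigma$-free form a set of dimension at most $2e+C-\sigma$.
\end{prop}

For an irreducible variety $B\subset Z_e$, let $V(B)\subset\hat X_{k(t)}$ be the Zariski closure of its members. Let $\mathcal T_B\subset\O(e)^5$ be the subsheaf generated by the tangent space of $B$ at a general point. We enlarge $k$ whenever we need generic points. The degree estimate in the next proof follows the pattern of Bost's algebraicity criterion \cite{Bost}.

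\begin{lem}\label{lem:dich}
Given $A\ge2$ and a function $\gamma\colon\mathbb N\to(0,1)$, there are $\delta'>0$ and $D'$ such that the following holds for $p$ and $e$ large. Let $B\subset Z_e$ be irreducible of degree at most $A^e$, and suppose $\dim V(B)\le m\le4$. Then either
\begin{enumerate}
\item $\mathcal T_B$ has rank $m$ and all its summands have degree at least $\delta'e$; or
\item for some $D\le D'$, there is an irreducible $B'\subset B$ through a generic point of $B$ with $\dim V(B')<m$, $\deg V(B')\le D$ and $\dim B'\ge\dim B-\gamma(D)e$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $D_i=\lceil2(8/\delta_i)^3\rceil$. Starting from $\delta_5=1/10$, choose positive $\delta_4,\ldots,\delta_1$ with $\delta_i\le\min(\delta_{i+1}/2,\gamma(D_{i+1})/5)$. Put $\delta_0=0$ and $j_i=\lfloor\delta_ie\rfloor$.

Take a generic $g\in B$ and generic points $t_1,t_2,\ldots$. Let $B_j$ be the component through $g$ of the set of members of $B$ agreeing with $g$ at $t_1,\ldots,t_j$. It has degree at most $A^e$. The numbers $m_j=\dim V(B_j)$ are non-increasing, and $\dim B_{j+1}=\dim B_j-m_j$.

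\medskip\noindent\emph{1. Inseparability is small.}
Suppose $m_{j_i}=m_{j_{i+1}}=m'$, and put $B'=B_{j_i}$ and $J=j_{i+1}-j_i$. Evaluation at the next $J$ points is a linear map on $B'$ with image of dimension $m'J$. Complete $m'J$ algebraically independent coordinates of this map to a transcendence basis of $k(B')$ by linear forms. By B\'ezout's theorem, the resulting finite field extension has degree at most $A^e$. An extension whose module of differentials has dimension $c$ has degree at least $p^c$. The differential of evaluation therefore has rank at least $m'J-e\log A/\log p$.

On the other hand, $\mathcal T_{B'}=\bigoplus\O(a_u)$ has rank at most $m'$, and the differential has rank at most $\sum\min(a_u+1,J)$. For large $p$ and $e$, it follows that $\mathcal T_{B'}$ has rank $m'$ and that every $a_u$ is at least $a=\delta_{i+1}e/4$.

If $m_{j_1}=m$, this gives (i). Otherwise two consecutive terms among $m_{j_1},\ldots,m_{j_5}$ are equal to some $m'<m$, and we take the corresponding $B'$. Its codimension in $B$ is at most $\gamma(D_{i+1})e$. It remains to show $\deg V(B')\le D_{i+1}$, and we may assume $m'\ge1$.

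\medskip\noindent\emph{2. The degree estimate.}
Consider polynomials $P(t,x)$ with $\deg_xP\le L$ and $\deg_tP<Le$, modulo those vanishing on $V(B')$. As $L\to\infty$, they form a space of dimension at least
\[(1+o(1))\,Le\,\deg V(B')\,L^{m'}/m'!.\]
Each defines a map $B'\to P_{2Le}$, and we filter by its order of vanishing $\nu$ at $g$. Since $\mathcal T_{B'}$ has rank $m'$, evaluation $B'_{k(t)}\to V(B')$ is smooth at $g$. The leading form therefore factors through $\mathcal T_{B'}$ generically, and hence everywhere, since $T_gB'$ generates this bundle. It is thus a non-zero section of $\mathrm{Sym}^\nu(\mathcal T_{B'}^\vee)(2Le)$. This forces $\nu\le2Le/a$, and the space has dimension at most $(1+o(1))\,2Le\,(2Le/a)^{m'}/m'!$. Hence $\deg V(B')\le2(2e/a)^{m'}\le D_{i+1}$.
\end{proof}

For a closed set $V\subset\hat X$, let $Z_e(V,x_0)$ consist of the $g\in Z_e$ with $g(\A^1)\subset V$ and $g(0)=x_0$. Suppose that all members of $B$ satisfy $g(0)=x_0$, and let $V_0$ be the flat limit of $V(B)$ at $t=0$. Then
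\begin{equation}\label{eq:spec}
\dim B\le\dim Z_e(V_0,x_0).
\end{equation}
Indeed, the closure of $\{(g(ut),u)\colon g\in B,\ u\ne0\}$ contains $(x_0,0)$. Its fiber at $u=0$ therefore has dimension $\dim B$, and this fiber lies in $Z_e(V_0,x_0)$.

\begin{lem}\label{lem:sub}
For every $D$ there are $c(D)>0$ and $C(D)$ such that the following holds for $p$ large in terms of $D$. Let $V\subsetneq\hat X$ be closed of degree at most $D$, and suppose that $x_0\ne0$ lies in no plane $\hat\ell\subset V$. Then
\[\dim Z_e(V,x_0)\le(2-c(D))e+C(D).\]
\end{lem}
\begin{proof}
We induct on $m=\dim V$, for all $D$ at once. The case $m=0$ is trivial. We may assume that $V$ is irreducible and contains $x_0$, so it is not a union of planes $\hat\ell$.

\medskip\noindent\emph{1. An effective divisor.}
We claim that the closure of $V$ in $\P^5$ has a resolution $\bar V$, with simple normal crossings boundary $\partial$ over infinity, on which $K+\partial+(2-\epsilon)H$ is $\Q$-effective for some $\epsilon>0$.

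Work first in characteristic zero, and let $Y$ be a resolution of the image of $V$ in $X$. Then $K_Y+2H$ is pseudo-effective, and it is big unless the image is covered by lines. This is clear unless $Y$ is a surface. For a surface, suppose $K_Y+aH$ is not pseudo-effective, with $a>3/2$. Its minimal model program contracts only $H$-trivial curves. It ends with $(\P^2,\O(1))$, which is impossible in $X$, or with a ruling by lines, in which case $a<2$.

If $V$ is not a cone, choose $\bar V$ with a generically finite morphism to $Y$. Then $K$ and $H$ exceed the pullbacks of their counterparts by effective divisors, and $\partial\ge2\epsilon H$ for small $\epsilon$. The claim follows. If $V$ is a cone, take for $\bar V$ the natural $\P^1$-bundle over $Y$, with zero section $Y_0$. Our divisor is then the pullback of $K_Y+(2-\epsilon)H$ plus $(1-\epsilon)Y_0$, and the claim follows again.

Let $V^*\subsetneq V$ be a closed set containing the images of the effective divisor and the exceptional locus. The pairs $(F,V)$ form a family of finite type over $\Z$. By spreading out and Noetherian induction, the claim holds for large $p$, with $1/\epsilon$ and $\deg V^*$ bounded in terms of $D$.

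\medskip\noindent\emph{2. The induction.}
Let $B$ be a component of $Z_e(V,x_0)$. By B\'ezout's theorem its degree is at most $A^e$, with $A=A(D)$. If its members lie in $V^*$, we use induction. Otherwise apply Lemma \ref{lem:dich}, with $\gamma$ equal to half the function $c$ for dimensions below $m$.

In case (ii), apply \eqref{eq:spec} to $B'$. The limit $V_0$ lies in $V$ and has smaller dimension, so induction applies. In case (i), lift the generic $g$ to $\bar g\colon\P^1\to\bar V$. It meets $\partial$ only at $t=\infty$, so derivations of $k(B)$ give sections of $\bar g^*T(-\log\partial)$. They generate it generically, whence
\[\dim B\le m-(K+\partial)\cdot\bar g\le m+(2-\epsilon)e.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:free}]
For any $u\le e$, the primitive $g$ with $h^1(\mathcal E_g(-u))\ne0$ are those for which a non-zero functional kills $\nabla F(g)P_{e-u}^5$. This condition involves equations of degree at most three in $O(e)$ variables. The components $B$ of this locus therefore have degree at most $A^e$, with $A$ absolute.

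Apply Lemma \ref{lem:dich} with $m=4$, $\gamma=c/2$ and $u=\lfloor\delta'e\rfloor$. Case (i) is impossible because $\mathcal T_B\subset\mathcal E_g$. In case (ii), take $g\in B'$ and $t_0$ generic. If $g(t_0)$ lies in no plane $\hat\ell$ contained in the fiber of $V(B')$ at $t_0$, then fixing $g(t_0)$ and applying \eqref{eq:spec} and Lemma \ref{lem:sub} gives $\dim B\le(2-c_1)e+O(1)$, with $c_1>0$ absolute.

Otherwise $V(B')$ is the cone over a line or a surface covered by lines. Only planes and quadrics contain two lines through a general point, so the line through $g(t_0)$ is unique. It defines a map to $S$ from a purely inseparable cover of $\P^1$. This map is constant, so $B\subset U_e$.

Thus, apart from $U_e$ and a set of dimension $(2-c_1)e+O(1)$, every primitive $g$ has $\lambda(g)\ge\delta'e-2$ and is a smooth point of dimension $2e+4$. Also $\dim U_e\le2e+4$. Writing $g=wg'$, we find that the solutions with $\deg w=\theta$ have dimension at most $2e-\theta+O(1)$. Both assertions follow, on taking $\delta$ small in terms of $\delta'$ and $c_1$.
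\end{proof}

\section{Local structure at base points}\label{sec:local}
Fix finitely many marked points $t_i\in\A^1$. A \emph{level} is a monic polynomial $\m$ whose roots are exactly these points. Let $J_\m$ be the scheme of solutions of $F(g)\equiv0\bmod\m$, and let $\L=\varprojlim J_\m$ be the arc space. A star on $J_\m$, $\L$ or $Z_e$ denotes the open set where $g$ vanishes at no marked point. The maps between the $J_\m^*$ are affine bundles. We omit pullbacks of complexes from the notation.

For monic $w$ supported at the marked points, let $T_w=w\L^*\cong\L^*$. We call $\deg w$ the \emph{order} of this stratum. If $w^3\mid\n$, then
\begin{equation}\label{eq:jets}
\{g\in J_\n\colon w\mid g\}\cong J_{\n/w^3}\times\A^{10\deg w}.
\end{equation}
Induction gives $\dim J_\n=4\deg\n$, so this subset has codimension $2\deg w$.

A complex on $J_\m$ or on an open subset has \emph{depth at least $a$} if it lies in $\pD^{\ge4\deg\m+a}$. By (P2), this is preserved on raising the level. Also, if $\deg\m\le e$, then
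\begin{equation}\label{eq:depth}
\text{a complex of depth at least $a$ pulls back to }\pD^{\ge2e+4+a}\text{ on }Z_e.
\end{equation}

Following Drinfeld \cite{Drinfeld}, let $\D(\m,u)$ parametrize a monic $W$ of degree $u$, a class $\bar g_1\bmod\m W$ and classes $\bar g_2,\ldots,\bar g_5\bmod\m W^2$, subject to
\[W\mid\partial_1F(\bar g),\qquad\m W^2\mid F(\bar g).\]
The first condition makes the second well defined. We allow $\m=1$ here.

\begin{lem}\label{lem:smooth}
Let $g\in Z_e$ be $\sigma$-free and $\deg\m\le\sigma$. Write its base divisor as $ww'$, with $w$ supported at the marked points and $w'$ away from them. In suitable coordinates, an \'etale neighborhood of $g$ has a smooth map, compatible with evaluation in $J_\m$, to
\[\D(\m,2\deg w)\times\D(1,2\deg w').\]
\end{lem}
\begin{proof}
Choose coordinates so that $\infty$ is neither marked nor a base point, and so that $\partial_1F(g)/(ww')^2$ vanishes neither at $\infty$ nor on $\m w'$. On an \'etale neighborhood, $\partial_1F$ has monic factors $W,W'$ specializing to $w^2,w'^2$. These define the map.

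Put $\Omega=WW'$ and $u=\deg(\m\Omega^2)\le5\sigma$. Writing nearby solutions as $\bar g+\m\Omega(h_1,\Omega h_2,\ldots,\Omega h_5)$ identifies the neighborhood with the zero locus of $F/(\m\Omega^2)\in P_{3e-u}$ in an affine bundle over the target. The derivative along the fibers is
\[h\mapsto\frac{\partial_1F(g)}{\Omega}h_1+\sum_{i\ge2}\partial_iF(g)h_i.\]
Its image contains all multiples of $\Omega$, since $h^1(\mathcal E_g(-u))=0$. The first term is surjective modulo $\Omega$, so the derivative is surjective.
\end{proof}

\begin{lem}\label{lem:arcs}
Let $\Psi$ be a constructible $\F_2$-complex on $J_\m$ of depth at least $a$, and let $i\colon T_w\to\L$ be the inclusion.
\begin{enumerate}
\item The complex $i^!\Psi$ on $T_w\cong\L^*$ comes from a constructible complex $\Psi_w$ on $J^*_{\m w^3}$ of depth at least $a+2\deg w$. It is conical if $\Psi$ is.
\item If $\deg\m\le\sigma$, the formation of $i^!\Psi$ commutes with pullback to $Z_e$ at every $\sigma$-free point.
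\end{enumerate}
\end{lem}
\begin{proof}
As the linear coordinates vary, $T_w$ is covered by the charts on which $\partial_1F(g/w)$ is a unit. Fix one, and put $\D=\D(\m,2\deg w)$.

Suppose that an arc $g$ over a ring lies in this chart modulo a nilpotent ideal. Weierstrass preparation writes $\partial_1F(g)$ uniquely as a unit times a monic $W$ congruent to $w^2$. Put $g=\bar g+\m W(h_1,Wh_2,\ldots,Wh_5)$. By Hensel's lemma, the equation $F(g)/(\m W^2)=0$ determines $h_1$ from arbitrary power series $h_2,\ldots,h_5$. Hence the formal completion of $\L$ along the chart is that of $\D\times\A^\infty$ along the corresponding open part of $\{W=w^2,\ w\mid\bar g\}$. This identification is over $J_\m$, and both loci have finitely generated ideals.

Apply (P4) \'etale locally to the maps from the spectrum of the common completion. It shows that, on the chart, $i^!\Psi$ is pulled back from its analogue on $\D$. So $i^!\Psi$ descends locally to $J^*_{\m w^3}$. It descends globally, to its direct image, because $\L^*\to J^*_{\m w^3}$ is a limit of affine bundles. The construction respects scaling.

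The map in Lemma \ref{lem:smooth} is compatible with this identification on formal completions. Smooth maps and projections off a factor commute with $i^!$ \cite{Deligne}, which proves (ii).

For the depth, let $Y\subset J^*_{\m w^3}$ be closed of codimension $c$. For sufficiently divisible $\n$, the set of $wg'\in J_\n$ with $g'\in Y$ has codimension $c+2\deg w$, by \eqref{eq:jets}. Local cohomology of $\Psi$ along it therefore starts in degree at least $a+c+2\deg w$. Pass to the limit over $\n$ and apply (P1).
\end{proof}

For $x\in\hat X^*$ and a single marked point, let $\delta_x$ be the constant $\F_2$-sheaf on $\G_mx\subset\hat X^*$. It has depth at least $-3$. We need an extension that has no local cohomology on the first two boundary strata.

\begin{lem}\label{lem:ext}
There is an absolute constant $m_*$ such that every $\delta_x$ extends to a conical constructible complex $\tilde\delta_x$ on $J_{t^{m_*}}$ with these properties.
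\begin{enumerate}
\item It has depth at least $-3$.
\item On $\L$, its local cohomology along $T_t$ and $T_{t^2}$ vanishes.
\item If $tg'\in T_t$ lies in its support, then $g'(0)$ lies on a line of $X$ through $x$.
\end{enumerate}
\end{lem}
\begin{proof}
Work on the open set $\L'$ of arcs of order at most two, and on its analogues $J'_m\subset J_{t^m}$. Scaling acts freely there, and we make all constructions on the quotients, so that they are conical.

Let $K=Rj_*\delta_x$ on $\L'$, where $j$ is the inclusion of $\L^*$. Extend across one stratum at a time. At each step the direct image is the cone of $i_*i^!$ applied to the extension by zero, mapping to that extension. So $K$ is constructible by Lemma \ref{lem:arcs}, and it descends to a complex $K_m$ on some $J'_m$ with $m\ge4$.

Let $K'_m=Rj_*\delta_x$, now formed on $J'_m$. Adjunction gives $K_m\to K_m'$, and on $\L'$ base change gives $K'_m\to K$. The composite is the identity of $K$, because it is so on $\L^*$. After pullback to some finite level $m_*$, the complex $K_m$ is therefore a direct summand of $K'_m$, and so it has depth at least $-3$. Let $\tilde\delta_x$ be its direct image from $J'_{m_*}$. This gives (i) and (ii).

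For (iii), let $\Gamma$ be the polarization of $F$. On the closure of the jets $ux+ty_1+t^2y_2+\cdots$ with $u\ne0$, we have
\[\Gamma(x,x,y_1)=0,\qquad\Gamma(x,y_1,y_1)+u\Gamma(x,x,y_2)=0.\]
When $u=0$ we also have $F(y_1)=0$, so $F$ vanishes on the span of $x$ and $y_1$.

This construction also works in characteristic zero. By the proof of Lemma \ref{lem:arcs}, the three properties concern complexes on schemes of finite type. They spread out by generic base change \cite{Deligne}. Noetherian induction on the space of pairs $(F,x)$ over $\Z[1/6]$ makes $m_*$ uniform.
\end{proof}

\section{Curves through many points}\label{sec:coh}
From now on $e$ is large, and
\[\sigma=\lfloor\delta e/2\rfloor,\qquad s=\lfloor\sigma/(m_*+20)\rfloor.\]
Call $(x_1,\ldots,x_s)\in X^s$ \emph{general} if no $D_0$-section contains more than $s/10$ of its entries. Fix such a tuple and distinct $z_1,\ldots,z_s\in\P^1$, and put
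\[M=\{g\in Z_e\colon g(z_i)\in\G_mx_i\text{ for all }i\}.\]

\begin{prop}\label{prop:coh}
Let $t_1,\ldots,t_j$ be further distinct points, with $0\le j\le s$. The evaluation map
\[\{g\in M\colon g(t_1),\ldots,g(t_j)\ne0\}\longrightarrow\G_m^s\times(\hat X^*)^j\]
induces a map on $R\Gamma(-,\Q_2)$ whose cone lies in degrees greater than $s/2$.
\end{prop}
\begin{proof}
It suffices to prove this with coefficients $\F_2$. Take the $z_i$ and $t_i$ as marked points, after moving them into $\A^1$.

\medskip\noindent\emph{1. The inductive statement.}
Let $I\subset\{1,\ldots,s\}$. Let $\Phi$ be a conical constructible complex of depth at least $a$ on $J^*_\m$, where $\m$ is a level for the marked points other than the $z_i$ with $i\in I$. Put $\Psi=\Phi\boxtimes(\boxtimes_{i\in I}\delta_{x_i})$, and let $E_f(\Psi)$ be the cone of
\[R\Gamma(\L^*,\Psi)\to R\Gamma(Z_f^*,\Psi).\]
Suppose that $R\ge0$, that $e/2+R\le f\le e$, and that $\deg\m+m_*|I|+3R\le\sigma$. We show by induction on $R$ that $E_f(\Psi)$ lies in degrees at least
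\[\beta=\min\big(a+|I|-2s/5,\ a-3|I|+R\big)-C-2.\]
The proposition follows by taking $\Phi$ constant, $a=0$, $|I|=s$, $R=4s$ and $f=e$.

Extend $\Psi$ to $\tilde\Psi=Rj_*\Phi\boxtimes(\boxtimes_{i\in I}\tilde\delta_{x_i})$, with $Rj_*\Phi$ formed on $J_\m$. This has depth at least $a_0=a-3|I|$. By (P3), its cohomology on $\L$ and on $Z_f$ is its stalk at zero. Hence $E_f(\Psi)[-1]$ is the cone of the map between the cohomology groups supported on $\L\setminus\L^*$ and $Z_f\setminus Z_f^*$. Filter these by the strata $T_w$ of order at most $R$ and the closed set of order greater than $R$. We must show that each resulting cone lies in degrees at least $\beta+1$.

\medskip\noindent\emph{2. Large order.}
In $Z_f$, the locus of order greater than $R$ is a finite union of copies of $Z_{f-R-1}$. In $J_\n$, for sufficiently divisible $\n$, it has codimension $2R+2$. By (P1), \eqref{eq:depth} and Proposition \ref{prop:free}, its cone lies in degrees at least $a_0+2R+1-C$.

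\medskip\noindent\emph{3. Non-free curves.}
Now let $\theta=\deg w$ satisfy $1\le\theta\le R$. On the stratum $wZ^*_{f-\theta}$, compare the pullback of $\tilde\Psi_w$ with $i^!\tilde\Psi$ formed on $Z_f$. Both lie in $\pD^{\ge2f+4+a_0}$. By Lemma \ref{lem:arcs}, their cone is supported on the points in the support of $\tilde\Psi$ that are not $\sigma$-free.

Outside $U_f$, these points have dimension at most $2f+C-\sigma$. Suppose that such a point lies in $\hat\ell\otimes P_f$. By Lemma \ref{lem:ext}(iii), it vanishes to order at least two at each $z_i$ with $i\in I$ and $x_i\notin\Sigma_\ell$. There are at least $|I|-s/10$ such indices. As $\ell$ varies, these points therefore have dimension at most $2f+4-4|I|+2s/5$. The cohomology of the cone thus lies in degrees at least
\[\min(a_0+\sigma+3-C,\ a+|I|-2s/5-1)\ge\beta+1.\]

\medskip\noindent\emph{4. The inductive step.}
It remains to bound $E_{f-\theta}(\tilde\Psi_w)$. By Lemma \ref{lem:ext}(ii) and the K\"unneth formula, $\tilde\Psi_w=0$ unless $w$ has multiplicity zero or at least three at each $z_i$ with $i\in I$. Let $I'$ be the set of indices of multiplicity zero, and put $u=|I\setminus I'|$, so that $\theta\ge3u$. Lemma \ref{lem:arcs} gives
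\[\tilde\Psi_w=\Phi'\boxtimes(\boxtimes_{i\in I'}\delta_{x_i}),\]
where $\Phi'$ has level of degree $\deg\m+m_*u+3\theta$ and depth at least $a-3u+2\theta$. The inductive hypothesis applies with $R-\theta$ in place of $R$. The two terms in the minimum defining $\beta$ increase by $2\theta-4u\ge1$ and by $\theta\ge1$, respectively. This completes the induction.
\end{proof}

Let $M'\subset M$ be the $\sigma$-free locus and $d_e=2e+4-3s$. By (P2), the constant sheaf on $M$ lies in $\pD^{\ge d_e}$. Since $M$ avoids $U_e$, we have $\dim(M\setminus M')\le d_e-s$. Hence Proposition \ref{prop:coh} also holds for $M'$. By Lemma \ref{lem:smooth}, its primitive locus $M'_{\rm pr}$ is smooth of pure dimension $d_e$.

\section{Recovering the singular series}\label{sec:series}
Call a base point $a$ of $g=wg'$ \emph{ordinary} if it is simple and $g'(a)\in X^\circ$.

\begin{lem}\label{lem:ord}
Let $\rho\colon A_j\to M'$ parametrize solutions with $j$ distinct ordered ordinary base points $a_1,\ldots,a_j$. The cohomology sheaves of $\rho^!\Q_2$ are those of
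\[\bigotimes_{i=1}^j g'(a_i)^*\big(\mathcal W[-1]\oplus\pi_*\Q_2(-1)[-2]\big).\]
\end{lem}
\begin{proof}
By Lemma \ref{lem:smooth} and the Chinese remainder theorem, $M'$ is \'etale locally smooth over a product of models $\D$, one for each base point. Multiplication by a unit does not change a model. By the K\"unneth formula, it suffices to study the solution space near $(t-a)g'$, where $a$ is the only base point.

Choose coordinates with $g'_1(a)\ne0$. Nearby polynomials have the form $(t-a)h+y$, where $a$ now varies and $y$ is constant with $y_1=0$. Blow up $y=0$, writing $y=\epsilon\bar y$. The first three coefficients of $F$ in powers of $t-a$ are divisible by $\epsilon^3,\epsilon^2,\epsilon$. After dividing, the equations at $\epsilon=0$ become
\[F(\bar y)=\Gamma(\bar y,\bar y,h(a))=\Gamma(\bar y,h(a),h(a))=0,\qquad F(h)=0.\]
They define a smooth scheme of the expected dimension, namely the pullback of $\pi$ to the stratum $y=0$. We obtain a finite resolution $\nu$, which is an isomorphism off the stratum and whose preimage of the stratum is this smooth divisor. The sequence $0\to\Q_2\to\nu_*\Q_2\to\mathcal W\to0$ and purity give the stated sheaves. The identifications glue, because each branch is labelled by the line along which $y$ tends to zero.
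\end{proof}

Let $M_j'$ parametrize pairs consisting of $g\in M'$ and a reduced divisor of $j$ base points of $g$. Write $\omega$ for the pullback to $M_j'$ of the dualizing complex of $M'$, and $\mathrm{sgn}$ for the sign local system. The alternating \v Cech complex of the finite map $M_1'\to M'$ resolves the extension by zero of the constant sheaf on $M'_{\rm pr}$. Tensoring with $\omega$ gives a spectral sequence
\begin{equation}\label{eq:ss}
E_1^{j,i}=H_c^i(M'_j,\omega\otimes\mathrm{sgn})\Rightarrow H_c^{i+j+2d_e}(M'_{\rm pr},\Q_2(d_e)).
\end{equation}

\begin{lem}\label{lem:conv}
We have $E_1^{j,i}=0$ whenever $i+j>-j/2$.
\end{lem}
\begin{proof}
We may order the $j$ points, at the cost of passing to a direct summand. Consider a stratum on which $j_1$ of them are ordinary and $j_2$ are not. Divide $g$ by the ordinary ones to get a solution $h$ of degree $e-j_1$. The possible $h$ form an open subset $M''$ of the analogue of $M$ in that degree. Put $d''=d_e-2j_1$.

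Let $Y$ parametrize $h$ with its $j_2$ chosen non-ordinary points. Each such point is multiple, or is one of the finitely many points where the primitive part of $h$ leaves $X^\circ$. The primitive parts have the expected dimension, so $\dim Y\le d''-2j_2$.

The fiber of our stratum over $Y$ is the configuration space of $j_1$ points in an open subset of $\P^1$. The curve $h$ passes through all the $x_i$, so by Lemma \ref{lem:mono} the pullback of $\mathcal W$ has no sections. Dualizing Lemma \ref{lem:ord}, the complex $\omega$ is the tensor product of $\omega_{M''}$, the dualizing complex of the fiber, and the dual of $\rho^!\Q_2$. Consider a term with $u$ factors $\pi_*\Q_2(-1)$. By Lemma \ref{lem:conf} and Poincar\'e duality, integrating the last two factors over the fiber gives a complex in degrees at most
\[-(j_1+u)-(j_1-u)/2\le-3j_1/2.\]
Finally, $\omega_{M''}\in\pD^{\le-d''}$, and this persists after tensoring with a sheaf and pulling back to $Y$. The stratum therefore contributes only in degrees $i\le-3j_1/2+\dim Y-d''\le-3j/2$.
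\end{proof}

We now let $F$ be defined over $\F_q$, fix $e$, and count over $\F_Q$ with $Q=q^m\to\infty$. In the rest of this section, places and densities refer to $\F_Q(t)$, and implied constants may depend on $F$ and $e$. They do not depend on the $z_i$ or $x_i$, by constructibility. Put $b=\lfloor s/40\rfloor$.

\begin{prop}\label{prop:count}
The number of primitive points of $(Z_e\setminus U_e)(\F_Q)$ is $Q^{2e+4}(\prod_v\tau_v+O(Q^{-b}))$.
\end{prop}
\begin{proof}
\emph{1. Counting in one fiber.}
Take the $z_i$ and $x_i$ rational over $\F_Q$, and put $j_0=4b+4$. For $j\le j_0$, let $\mathcal G_j$ be the compactly supported direct image of $\omega$ on the space of reduced divisors $w$ of degree $j$ avoiding the $z_i$. Its stalk at $w$ is dual to the cohomology of $M'$ supported on $\{w\mid g\}$. By Proposition \ref{prop:coh} and Mayer--Vietoris, in degrees above $-s/2$ this stalk agrees, compatibly with Frobenius, with the dual of
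\[R\Gamma(\G_m^s)\otimes\bigotimes_{t\in w(\bar\F_Q)}R\Gamma_{\{0\}}(\hat X).\]
This dual has trace $(1-Q^{-1})^s\prod_{v\mid w}(1-\tau_v)$. In degree $i$ it has weights at most $i+j$, because $H^u_{\{0\}}(\hat X)=\tilde H^{u-1}(\hat X^*)$ and $\hat X^*$ is smooth.

Let $\tilde E^{j,i}$ be the $i$th compactly supported cohomology of $\mathrm{sgn}$ tensored with the truncation of $\mathcal G_j$ to degrees above $-s/2$. By \cite{Weil2}, it has weights at most $i+j$. By Lemma \ref{lem:conv} and the inequality $s/2>3j_0+2b+3$, these groups make up the $E_1$ page of \eqref{eq:ss} in total degrees at least $-2b-2$. The abutment also has weights at most its total degree. Thus the alternating traces on the abutment and on the $\tilde E^{j,i}$ differ only by terms of weight at most $-2b$. The trace formula gives
\[Q^{-d_e}\#M'_{\rm pr}(\F_Q)=(1-Q^{-1})^s\sum_{\deg w\le j_0}\mu(w)\prod_{v\mid w}(1-\tau_v)+O(Q^{-b}).\]
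Here undoing the truncation costs $O(Q^{(3j_0-s/2)/2})$. Since $1-\tau_v=O(q_v^{-3/2})$, we may complete the sum. We may also restore $M\setminus M'$. The number of primitive points of $M$ is therefore
\begin{equation}\label{eq:fiber}
Q^{d_e}(1-Q^{-1})^s\Big(\prod_{v\ne z_1,\ldots,z_s}\tau_v+O(Q^{-b})\Big).
\end{equation}

\medskip\noindent\emph{2. Averaging.}
The $D_0$-sections form a family of bounded dimension. The tuples that are not general thus have codimension at least $s/10-O(1)\ge b$ in $X^s$. Also $\#X(\F_Q)=Q^3\tau_{z_i}/(1-Q^{-1})$. Summing \eqref{eq:fiber}, we find that for each choice of the $z_i$ the number of primitive $g$ with $(g(z_i))_i$ general is
\[Q^{2e+4}\Big(\prod_v\tau_v+O(Q^{-b})\Big).\]
Such a $g$ lies in no $D_0$-section. Conversely, if $g$ lies in no $D_0$-section, the same dimension count shows that $(g(z_i))_i$ is general for all but a proportion $O(Q^{-b})$ of the choices of the $z_i$. Averaging, the last formula counts the primitive solutions lying in no $D_0$-section.

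Finally, evaluation at $\sigma$ points is smooth on the primitive $\sigma$-free locus, so the curves there that lie in some $D_0$-section have codimension at least $\sigma-O(1)$. Together with Proposition \ref{prop:free}, this shows that the remaining primitive points outside $U_e$ are negligible.
\end{proof}

\section{Completing the proof}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Write solutions as $wg'$ with $\deg w=\theta$, so that $w$ ranges over $\P^\theta$. Apply Proposition \ref{prop:count} when $\theta\le e/2$ and Proposition \ref{prop:free} otherwise. We have $\sum_\theta\#\P^\theta(\F_Q)Q^{-2\theta}=\prod_v(1-q_v^{-2})^{-1}$. Let $\mathfrak S_m$ be the product of the $\ell_v(F)$ over the places of $\F_{q^m}(t)$. With Lemma \ref{lem:lines}, we obtain
\begin{equation}\label{eq:limit}
a_m:=q^{-m(2e+4)}\#Z_e(\F_{q^m})-q^{-2m}\#S(\F_{q^m})=\mathfrak S_m+O_{F,e}(\rho^m)
\end{equation}
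as $m\to\infty$, where $\rho=q^{-2\eta e}$ and $\eta>0$ is absolute. We must pass to $m=1$ with control of the dependence on $e$.

By orthogonality, $\#Z_e(\F_{q^m})$ is a normalized exponential sum for a quartic polynomial in $8e+6$ variables. Bombieri's bound \cite{Bombieri} says that the $L$-function of a sum of degree $u$ in $N$ variables has at most $(4u+5)^N$ zeros and poles. Hence $a_m$ is a signed sum of at most $A^e$ terms $\alpha^m$, with $A$ absolute.

By the Weil conjectures, the density $\tau_v$ at a place of $\F_{q^m}(t)$ of degree $f$ equals $1+\sum_{i=1}^{21}\pm\beta_i^{mf}$, with $|\beta_i|\le q^{-3/2}$. The number of such places is a polynomial in $q^m$ of degree $f$ whose coefficients have absolute sum at most two. Expanding logarithms gives $\log\mathfrak S_m=\sum c'_\gamma\gamma^m$. A term coming from degree $f$ and the $i$th power in the logarithm has $|\gamma|\le q^{-fi/2}$, so
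\[\sum|c'_\gamma||\gamma|^{1/2}\le\sum_{f,i\ge1}2\cdot22^iq^{-fi/4}\ll1.\]
Exponentiating gives $\mathfrak S_m=\sum c_\gamma\gamma^m$, where $\sum|c_\gamma||\gamma|^{1/2}\ll1$ and only finitely many $\gamma$ have modulus greater than $\rho$.

By \eqref{eq:limit}, the terms of modulus greater than $\rho$ in the two expansions coincide. Consequently,
\[|a_1-\mathfrak S_1|\le A^e\rho+O(\rho^{1/2})\ll q^{-\eta e},\]
provided that $p_0\ge A^{1/\eta}$. This is the first formula.

Let $N_e^\circ$ count the solutions outside $U_e$. By Lemma \ref{lem:lines}, it satisfies the first formula with the term involving $S$ omitted. M\"obius inversion shows that the primitive ones number $N^\circ_e-(q+1)N^\circ_{e-1}+qN^\circ_{e-2}$. Dividing by $q-1$ gives the second formula.
\end{proof}

\end{document}
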